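\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\uop}{\boldsymbol{u}}
\newcommand{\vop}{\boldsymbol{v}}
\newcommand{\xop}{\boldsymbol{x}}
\newcommand{\pop}{\boldsymbol{p}}
\newcommand{\Oop}{\boldsymbol{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\St}{\mathfrak{S}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Spectral determinants and plane partitions]{On the spectral determinants of mirror curves, plane partitions and Donaldson--Thomas invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
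We prove an exact formula for the Fredholm determinant of the quantised mirror curve of any abelian orbifold $\C^3/G$, local $\mathbb P^2$ being the simplest case. The product of the determinants at $\hbar$ and $-\hbar$ is the normalised generating function of coloured plane partitions, with weights that are monomials in the determinants themselves. We deduce that, near the orbifold point and in any genus, the determinant is the Borel sum of its semiclassical expansion, that this expansion is resurgent, and that its Stokes constants are the Donaldson--Thomas invariants.
\end{abstract}
\maketitle

\section{Introduction}
The topological string/spectral theory correspondence \cite{GHM,CGM} attaches a Fredholm determinant to the mirror curve of a toric Calabi--Yau threefold and relates it to curve counting. A second circle of conjectures concerns the divergent series attached to the same curve. Their Borel singularities should be central charges of D-branes, and their Stokes constants should be Donaldson--Thomas (DT) invariants, see \cite{GMN,Br,KS2,GM,AMP} and the review \cite{Gu}.

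For an orbifold $\C^3/G$, the quantised curve has the form
\begin{equation}\label{op}
\Oop_\kappa=1+\uop+\vop+\sum_{r=1}^g\kappa_r\,e^{\alpha_r\log\uop+\gamma_r\log\vop},\qquad \uop\vop=e^{i\hbar}\vop\uop,
\end{equation}
where $g$ is the genus. Local $\mathbb P^2$, with Planck constant $\hbar/3$, is the case $g=1$, $\alpha_1=\gamma_1=1/3$.

The relation with DT invariants has been worked out for geometries whose wall-crossing transformations commute \cite{ASTT,BT,Ko}. For local $\mathbb P^2$ they do not commute. There the conjectures have been tested numerically in \cite{GM,DK}, and the Stokes constants of the first spectral trace have been computed from its closed form in \cite{Re,FR}. The spectral problem at complex $\hbar$ has been approached through solutions of difference equations in \cite{KaSe}, which is our starting point.

In this paper we show that $\Xi(\kappa,\hbar)=\det(\Oop_\kappa\Oop_0^{-1})$ satisfies an exact functional equation in $\hbar$, given by the noncommutative DT partition function (Theorem~\ref{T1}). From it we obtain Borel summability and the full resurgent structure of $\Xi$ near $\kappa=0$ (Theorem~\ref{T2}). The resurgent structure persists wherever the DT invariants can be continued by wall-crossing (Theorem~\ref{T3}). We treat triangular Newton polygons only, and mass parameters, if any, keep their orbifold values.

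The proof compares two Gauss factorisations of one connection operator. Its combinatorial side is modelled on \cite{OR} and on the description of the twist of a Grassmannian by dimers and by DT transformations \cite{MS,We}.

\section{Definitions and notation}
\subsection{The quantum dilogarithm}
Let $\xop$ and $\pop=\frac1{2\pi i}\partial_x$ be the Heisenberg operators in $L^2(\R)$. For $\re\bb>0$ we put
\[
\hbar=2\pi\bb^2\in\C\setminus\R_{\le0},\quad s=\frac{4\pi^2i}\hbar,\quad p=e^{-s},\quad \uop=e^{2\pi\bb\xop},\quad\vop=e^{2\pi\bb\pop},
\]
so that $\vop$ is the shift $x\mapsto x-i\bb$. We use the standard properties \cite{FKV} of Faddeev's function
\[
\Phi(x)=\exp\int_{\R+i0}\frac{e^{-2ixw}}{4\sinh(\bb w)\sinh(w/\bb)}\frac{dw}w .
\]
It tends to $1$ as $\re x\to-\infty$, its poles are $i(m+\frac12)\bb+i(n+\frac12)/\bb$ with $m,n\ge0$, and
\[
\Phi(x-\tfrac{i\bb}2)=(1+e^{2\pi\bb x})\Phi(x+\tfrac{i\bb}2),\qquad \Phi(x)\Phi(-x)=e^{\pi i(\bb^2+\bb^{-2})/12}e^{\pi ix^2}.
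\]

\subsection{The spectral determinant}
Fix real numbers $\alpha_r,\beta_r,\gamma_r>0$ with $\alpha_r+\beta_r+\gamma_r=1$, $1\le r\le g$. Put
\[
F_r(x)=e^{2\pi\bb\alpha_rx}\frac{\Phi(x+i(1-\gamma_r)\bb/2)}{\Phi(x-i(1-\gamma_r)\bb/2)},\qquad W_r(x)=F_r(x-\tfrac{i\gamma_r\bb}2).
\]
The operator $\vop^\gamma/(1+\vop)$ is the convolution with
\[
k_\gamma(x)=\frac1{2\bb\sin\pi(\gamma+ix/\bb)}=k_0(x-i\gamma\bb).
\]
Since $W_r$ and $k_{\gamma_r}$ are Schwartz functions, $\rho_r:=W_r(\xop)\vop^{\gamma_r}/(1+\vop)$ is of trace class. As in \cite{KM}, the difference equation of $\Phi$ gives
\begin{equation}\label{fact}
\Oop_\kappa=\Phi(\xop-\tfrac{i\bb}2)\Big(1+\sum_r\kappa_r\rho_r\Big)(1+\vop)\,\Phi(\xop+\tfrac{i\bb}2)^{-1}.
\end{equation}
The \emph{spectral determinant} of \cite{GHM,CGM} is accordingly the entire function
\[
\Xi(\kappa)=\Xi(\kappa,\hbar):=\det\Big(1+\sum_r\kappa_r\rho_r\Big),\qquad\kappa\in\C^g.
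\]
Shifting the contours of integration, we get
\begin{equation}\label{tr}
\Tr\rho_{r_1}\cdots\rho_{r_l}=\int_{\R^l}\prod_{n\in\Z/l\Z}F_{r_n}(x_n)\,k_{(\gamma_{r_n}+\gamma_{r_{n+1}})/2}(x_n-x_{n+1})\,dx_n .
\end{equation}
For $g=1$ these are the traces of the kernel of \cite{KM}. They are holomorphic in $\hbar$ and continuous in the exponents. For real $\bb$, complex conjugation reverses the order of the factors. Hence $\overline{\Xi(\kappa,\hbar)}=\Xi(\bar\kappa,\bar\hbar)$.

\subsection{Plane partitions}
Let $t_1,t_2,t_3$ be the maps of $\C^g$ that multiply $\kappa_r$ by $e^{2\pi i\alpha_r}$, $e^{2\pi i\beta_r}$, $e^{2\pi i\gamma_r}$, so that $t_1t_2t_3=1$. A \emph{plane partition} is a finite order ideal $\lambda\subset\Z_{\ge0}^3$. We define
\begin{equation}\label{X}
X(\kappa):=p\prod_{a=1}^3\frac{\Xi(t_a^{-1}\kappa)}{\Xi(t_a\kappa)},\qquad
\cM(\kappa):=\sum_\lambda\prod_{(i,j,k)\in\lambda}X(t_1^it_2^jt_3^k\kappa).
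\end{equation}
A ratio of the same shape as $X$ occurs in the Bethe equations of \cite{FJMM}. For $\im\hbar>0$ we have $|p|<1$. The series then converges for small $\kappa$, and $\cM(0)$ is MacMahon's function $M(p)=\prod_{n\ge1}(1-p^n)^{-n}$.

\subsection{Orbifolds and their central charges}
In the \emph{orbifold case}, the triples $(\alpha_r,\beta_r,\gamma_r)$ are the barycentric coordinates of the interior lattice points of a lattice triangle. The corresponding threefold is $\C^3/G$ with $G\subset SL_3(\C)$ finite and diagonal. The character group $\hat G$ acts on $\C^g$, and the three coordinate characters, denoted again by $t_a$, act as above. For $j\in\hat G$ we write $\Xi_j,X_j,\cM_j$ for the values of $\Xi,X,\cM$ at $j\kappa$. Thus $\cM_j$ is the generating series of $\hat G$-coloured plane partitions in the variables $(X_{j'})_{j'\in\hat G}$.

For $l\in\Z_{\ge0}^g$ let $(a_1,a_2,a_3)=\sum_rl_r(\alpha_r,\beta_r,\gamma_r)$, and put
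\begin{equation}\label{J0}
J_0(\kappa):=-\frac1{2\pi}\sum_{l\ne0}\Gamma(a_1)\Gamma(a_2)\Gamma(a_3)\frac{(-\kappa)^l}{l!}.
\end{equation}
To $\nu=(\mu,k)\in\Lambda:=\Z^{\hat G}\oplus\Z$ we associate a monomial and its \emph{central charge},
\[
Y_\nu:=p^k\prod_j\Xi_j^{-\mu_j},\qquad Z(\nu):=k+\frac1{4\pi^2i}\sum_j\mu_jJ_0(j\kappa).
\]
For $d\in\Z^{\hat G}$, formula \eqref{X} writes $\prod_jX_j^{d_j}$ as $Y_{\bar d}$ with $\bar d\in\Lambda$. We put $Z(d):=Z(\bar d)=\sum_jd_jZ_j$. By the reflection formula for $\Gamma$,
\[
Z_j=\sum_{l}\frac{(j\kappa)^l}{l!\,\Gamma(1-a_1)\Gamma(1-a_2)\Gamma(1-a_3)},
\]
which are the hypergeometric periods of the mirror curve.

\subsection{Donaldson--Thomas invariants}
The McKay quiver has the vertices $j\in\hat G$, the arrows $j\to jt_a$, and the cubic potential which makes the arrows commute. Assume that $\re Z_j>0$ for all $j$. Let $\DT(d)=\DT(-d)\in\mathbb Q$ be the generalised DT invariant \cite[\S7]{JS} of its representations of dimension $d\ge0$, semistable for the slope $-\im Z/\re Z$. We set $\DT(d)=0$ for all other $d$, and $\epsilon(d):=(-1)^{\sum_jd_j^2-\sum_{j,a}d_jd_{jt_a}}$.

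To a ray $\ell\subset\C_{\ne0}$ we associate an operator on families $y=(y_\nu)_{\nu\in\Lambda}$,
\[
(\mathfrak d_\ell y)_\nu:=-\sum_{Z(d)\in\ell}\epsilon(d)\DT(d)\,(\mu\cdot d)\,y_{\nu+\bar d},\qquad\nu=(\mu,k).
\]
Its exponential is the Kontsevich--Soibelman transformation. For instance, if the classes on $\ell$ are proportional and $\DT(d)=\sum_{n|d}\Omega(d/n)/n^2$, it acts on the family $(Y_\nu)$ by
\[
\Xi_j\mapsto\Xi_j\prod_{Z(d)\in\ell}(1-\epsilon(d)X^d)^{-d_j\Omega(d)}.
\]
Products over rays are ordered so that the factors are applied in counterclockwise order.

We use the following known result. \emph{The product of the $\exp\mathfrak d_\ell$ over the right half-plane does not depend on $Z$, and it acts by}
\begin{equation}\label{DT}
Y_\nu\mapsto Y_\nu\prod_j\cM_j^{\mu_j}.
\end{equation}
The independence of $Z$ is the wall-crossing formula \cite{KS1}, \cite[\S7.3]{JS}. When all $Z_j=1$, there is a single factor. By \cite[\S7.4]{JS}, it multiplies $\Xi_j^{-1}$ by the series whose coefficient at $X^d$ is $(-1)^{d_j}\epsilon(d)$ times the noncommutative DT invariant framed at $j$. By \cite{MR}, this coefficient is the number of plane partitions with colour vector $d$.

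We put $\St_\ell:=\exp\mathfrak d_\ell$, except that on the rays $\pm\R_{>0}$ we include the further factor $M(p^{\pm1})^{\mp\sum_j\mu_j}$, where $p$ acts as the shift $k\mapsto k+1$. This factor commutes with all $\mathfrak d_\ell$ and reflects the normalisation $\Xi(0)=1$. For a ray or a convex sector $\Delta$, we write the product of the $\St_\ell$ with $\ell\subset\Delta$ as
\[
(\St_\Delta y)_\nu=\sum_{\omega\in\Lambda}c^\Delta_{\nu,\omega}\,y_{\nu+\omega},\qquad c^\Delta_{\nu,0}=1.
\]
We call $\omega\ne0$ \emph{active} if $c^\ell_{\nu,\omega}\ne0$ for some $\nu$ and some ray $\ell$. A bounded set contains $Z(\omega)$ for only finitely many active $\omega$.

\section{Formulation of the results}
\begin{theorem}\label{T1}
For any exponents, any $\hbar$ with $\im\hbar>0$ and all sufficiently small $\kappa$,
\begin{equation}\label{main}
\Xi(\kappa,\hbar)\,\Xi(\kappa,-\hbar)=\frac1{M(p)}\sum_\lambda\prod_{(i,j,k)\in\lambda}X(t_1^it_2^jt_3^k\kappa).
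\end{equation}
In the orbifold case, the series converges and \eqref{main} holds for every $\kappa\in\C^g$ at which no $\Xi_j$ vanishes.
\end{theorem}
\begin{remark}
Expanded in $\kappa$, the theorem expresses every fermionic spectral trace (Taylor coefficient of $\Xi$) at $-\hbar$ as a polynomial in those at $\hbar$, with power series in $p$ as coefficients. For local $\mathbb P^2$, the first order gives $\Tr\rho_1(-\hbar)=-(1+3\sqrt3\,i\,p+\cdots)\Tr\rho_1(\hbar)$. This agrees with the first Stokes constant $3\sqrt3\,i$ of \cite{Re}.
\end{remark}

In the orbifold case we shall obtain expansions $Y_\nu\sim e^{-sZ(\nu)}\sum_{k\ge0}y_{\nu,k}s^{-k}$. Their \emph{Borel transforms} are $f_\nu(\zeta):=\sum_ky_{\nu,k}\zeta^k/k!$.

Let $D$ be a convex open neighbourhood of $0$, which we cut along the half-lines $[1,\infty[\,Z(\omega)$ with $\omega$ active. We say that $\sP(D)$ holds if every $f_\nu$ extends holomorphically to the cut domain, has boundary values $f^\pm_\nu(\zeta)=\lim_{\varepsilon\downarrow0}f_\nu(e^{\pm i\varepsilon}\zeta)$ in $L^2_{\rm loc}$ on each ray $\ell$, and
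\begin{equation}\label{jump}
f_\nu^+(\zeta)=\sum_{|Z(\omega)|<|\zeta|}c^\ell_{\nu,\omega}\,f^-_{\nu+\omega}(\zeta-Z(\omega)),\qquad\zeta\in\ell\cap D.
\end{equation}
Thus $\sP(\C)$ says that the Stokes automorphism along each ray $\ell$ is $\St_\ell$.

\begin{theorem}\label{T2}
In the orbifold case, the following holds for all $\kappa$ near $0$.
\begin{enumerate}
\item[(i)] As $\hbar\to0$, $\log\Xi\sim\sum_{k\ge0}J_k(\kappa)\hbar^{2k-1}$. For small $\hbar>0$, $\log\Xi$ is the Borel sum of this series.
\item[(ii)] The property $\sP(\C)$ holds.
\item[(iii)] For every $L$ there is a finite set $S_L\subset Z(\Lambda)$ such that each $f_\nu$ continues analytically along every path from $0$ of length less than $L$ that avoids $S_L\setminus\{0\}$ and does not return to $0$.
\end{enumerate}
\end{theorem}

Let $B$ be a connected and simply connected complex manifold with a local isomorphism $\kappa\colon B\to\C^g$ sending a base point to $0$. Assume that the germs $J_0(j\kappa)$ continue analytically to $B$. Assume also that the numbers $\DT(d)$ extend to a continuous family of stability data on $B$ in the sense of \cite{KS1}. What we use of this is the following.
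\begin{enumerate}
\item[(a)] Locally on $B$, there is $c>0$ with $|Z(d)|\ge c\|d\|$ whenever $\DT(d)\ne0$.
\item[(b)] If, at $\sigma\in B$, the boundary rays of $\Delta$ miss $Z(\Lambda)$, then for each $\omega$ the family $(c^\Delta_{\nu,\omega})_\nu$ is constant near $\sigma$.
\end{enumerate}
\begin{theorem}\label{T3}
Under these assumptions, all $J_k(j\kappa)$ continue analytically to $B$, and statements \textup{(ii)} and \textup{(iii)} hold at every point of $B$.
\end{theorem}
\begin{remark}
The assumptions on $\DT$ hold whenever $\re Z_j>0$ on $B$ for all $j$. For local $\mathbb P^2$, stability conditions over the universal cover of the whole moduli space are constructed in \cite{BM}, and their invariants are studied in \cite{BDLP}.
\end{remark}

\section{Jost solutions}
In this section and the next, $\hbar=i\eta$ with $\eta>0$ small, and $\kappa$ lies in a small polydisc. We use the variable $\xi=2\pi\bb x$, in which $\vop$ is the shift by $\eta$ and the real $x$-axis is the line $\Gamma=e^{\pi i/4}\R$. By \emph{the strip} we mean $\Gamma+[-\varepsilon,\eta+\varepsilon]$ for a small $\varepsilon>0$. Put
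\[
z^{1/2}:=e^{-\pi i(\xi-\eta/2)/\eta}=ie^{\pi x/\bb},\qquad \mathcal G(\xi):=\Phi(0)^2e^{(\xi-\eta/2)^2/2\eta},
\]
and note that $\mathcal G$ is real on the real axis. The product formula for $\Phi$ reads
\begin{equation}\label{phi}
\phi(\xi):=\Phi(x+\tfrac{i\bb}2)=\frac{(-e^{\xi-\eta};e^{-\eta})_\infty}{(-p^{1/2}z;p)_\infty}=\mathcal G(\xi)\frac{(-p^{1/2}/z;p)_\infty}{(-e^{-\xi};e^{-\eta})_\infty}.
\end{equation}
This function has no zeros or poles in the strip. The shift $\xi\mapsto\xi-2\pi i$ multiplies $z$ by $p$, and
\begin{equation}\label{shift}
\phi(\xi-2\pi i)=(1+p^{1/2}z)\phi(\xi),\qquad\mathcal G(\xi-2\pi in)=p^{n^2/2}z^n\mathcal G(\xi).
\end{equation}
The equation $\Oop_\kappa\Psi=0$ is
\begin{equation}\label{E}
(1+e^\xi)\Psi(\xi)+\Psi(\xi+\eta)+\sum_r\kappa_re^{\alpha_r(\xi+\gamma_r\eta/2)}\Psi(\xi+\gamma_r\eta)=0.
\end{equation}
The substitution $\Psi=\phi\psi$ turns it into
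\begin{equation}\label{e}
\psi(\xi)+\psi(\xi+\eta)=f(\xi),\qquad f(\xi):=-\sum_r\kappa_rW_r\,\psi(\xi+\gamma_r\eta),
\end{equation}
where $W_r=e^{\alpha_r(\xi+\gamma_r\eta/2)}\phi(\xi+\gamma_r\eta)/\phi(\xi+\eta)$.

\begin{proposition}\label{jost}
Equation \eqref{e} has a solution $\psi$, holomorphic in the strip, such that $z^{1/2}\psi$ is bounded uniformly in $\kappa$, tends to $1$ at the end $z\to0$, and tends to
\[
R(\kappa):=\Xi(t_3\kappa)/\Xi(\kappa)
\]
at the end $z\to\infty$. A holomorphic solution in the strip which is $o(|z|^{1/2}+|z|^{-1/2})$ at both ends vanishes.
\end{proposition}
\begin{proof}
We look for $\psi=z^{-1/2}+k_0*f$, the convolution being taken over real $x$. The functions $k^\pm_\gamma(x):=e^{\pm\pi x/\bb}k_\gamma(x)$ are bounded on $\R$. So the kernels
\[
K^\pm_\kappa(x,y):=\sum_r\kappa_rW_r(x)k^\pm_{\gamma_r}(x-y)
\]
define contractions of $L^1(\R)$, and both have the Fredholm series $\Xi(\kappa)$. The second equation in \eqref{e} becomes
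\[
(1+K_\kappa^+)(z^{1/2}f)=-A,\qquad A:=\sum_r\kappa_re^{\pi i\gamma_r}W_r,
\]
and we solve it in $L^1(\R)$. Then $\psi$ is holomorphic between $\Gamma$ and $\Gamma+\eta$, so $f$ is holomorphic near $\Gamma$. Moving the contour slightly extends $\psi$ to the strip, and the residue theorem gives the first equation in \eqref{e}.

By dominated convergence, the limits of $z^{1/2}\psi$ are $1$ and
\[
1-\frac1{i\bb}\int(1+K^+_\kappa)^{-1}A\,dx=\frac{\det(1+K^+_\kappa-(i\bb)^{-1}A\otimes1)}{\det(1+K_\kappa^+)}.
\]
Since $k_\gamma^+-e^{\pi i\gamma}/(i\bb)=e^{2\pi i\gamma}k_\gamma^-$, the numerator is $\det(1+K^-_{t_3\kappa})=\Xi(t_3\kappa)$.

For the second statement let $\varpi=|z|^{1/2}+|z|^{-1/2}$. We have $|k_\gamma(x-y)|\le C\varpi(x)/\varpi(y)$. Hence convolution with $k_\gamma$ takes $L^1(dx/\varpi)$ to functions which are $o(\varpi)$, and $\sum_r\kappa_r\rho_r$ is a contraction of this space. If $\psi=o(\varpi)$ solves \eqref{e}, then $f\in L^1(dx/\varpi)$ on $\Gamma$ and on nearby parallel lines. The function $z^{1/2}(\psi-k_0*f)$ is $\eta$-periodic, so it is holomorphic in $z\in\C_{\ne0}$. It is $o(1)$ at $0$ and $o(z)$ at $\infty$, so it vanishes. Thus $(1+\sum_r\kappa_r\rho_r)f=0$, and $f=\psi=0$.
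\end{proof}

By \eqref{E}, the \emph{Jost solution} $\Psi(\xi;\kappa):=\phi\psi$ extends meromorphically to $\C$. Its poles lie to the left of the strip, on the lines $\im\xi\in\pi+2\pi\Z$. The functions
\[
\Psi_{m,n}(\xi):=p^{n/2}z^m\Psi(\xi-2\pi in;\kappa_{m,n}),\qquad\kappa_{m,n}:=t_3^{-m}t_1^n\kappa,\quad m,n\in\Z,
\]
all solve \eqref{E} with the same $\kappa$. We write $R_{m,n}:=R(\kappa_{m,n})$, which is $1+O(|\kappa|)$ uniformly in $m,n$.

\begin{proposition}
One has
\begin{equation}\label{three}
\Psi_{m,n+1}=\Psi_{m,n}+w_{m,n}\Psi_{m+1,n},\qquad w_{m,n}:=p^{n+1/2}\frac{R_{m,n+1}}{R_{m+1,n}},
\end{equation}
and
\begin{equation}\label{flip}
w_{m,n}/w_{m,n-1}=X(\kappa_{m,n}).
\end{equation}
\end{proposition}
\begin{proof}
It suffices to prove \eqref{three} for $m=n=0$. The $W_r$ tend to zero at both ends of any strip parallel to $\Gamma$. So, by \eqref{e}, the limits of $z^{1/2}\psi$ are the same in all such strips. By \eqref{shift},
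\[
\Psi_{0,1}/\phi=(1+p^{1/2}z)\,p^{1/2}\psi(\xi-2\pi i;t_1\kappa).
\]
This solution of \eqref{e} is holomorphic in the strip. It is asymptotic to $z^{-1/2}$ as $z\to0$ and to $p^{1/2}R_{0,1}z^{1/2}$ as $z\to\infty$. The same is true of $(\Psi_{0,0}+w_{0,0}\Psi_{1,0})/\phi$, so the two coincide by Proposition~\ref{jost}.

With $\kappa'=\kappa_{m,n}$, the left-hand side of \eqref{flip} is
\[
p\,\frac{R(t_1\kappa')R(t_2\kappa')}{R(t_3^{-1}\kappa')R(\kappa')},
\]
which equals $X(\kappa')$ because $t_1t_2t_3=1$.
\end{proof}

\section{The connection operator}
\subsection{Limits along the real axis}
For a solution $\Psi$ of \eqref{E} we put
\[
L_-\Psi(\xi):=\lim_{k\to\infty}(-1)^k\Psi(\xi-k\eta),\qquad L_+\Psi(\xi):=\lim_{k\to\infty}(-1)^k(\Psi/\mathcal G)(\xi+k\eta).
\]
Let $\mathcal H$ be the Hilbert space of $\eta$-antiperiodic functions on $\R$, with the orthonormal basis $e_m:=z^{m-1/2}$, $m\in\Z$.

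\begin{proposition}\label{lim}
There is a bounded operator $S$ in $\mathcal H$ such that $L_+\Psi=SL_-\Psi$ for every continuous solution of \eqref{E} on $\R$ which is bounded at $-\infty$. For the Jost solution,
\[
L_-\Psi=z^{-1/2}U(z)\quad(\im\xi<\tfrac\pi2),\qquad L_+\Psi=z^{-1/2}V(1/z)\quad(\im\xi>-\tfrac\pi2).
\]
Here $U$ and $V$ are holomorphic in the disc of radius $p^{-1/4}$ and bounded uniformly in $\kappa$, with $U(0)=1$ and $V(0)=R(\kappa)$.
\end{proposition}
\begin{proof}
By \eqref{phi}, $\phi$ at $-\infty$ and $\phi/\mathcal G$ at $+\infty$ approach the periodic functions $1/(-p^{1/2}z;p)_\infty$ and $(-p^{1/2}/z;p)_\infty$. These are invertible in the regions considered, so it suffices to treat $\psi=\Psi/\phi$.

The $W_r$ decay exponentially at both ends of the real $\xi$-axis. Iterating \eqref{e}, we get
\[
\psi(\xi)=u(\xi)-\sum_{k\ge1}(-1)^kf(\xi-k\eta),\qquad u(\xi):=\lim_{k\to\infty}(-1)^k\psi(\xi-k\eta).
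\]
The sum involves $\psi$ only to the left of $\xi$. It defines an operator of norm $O(|\kappa|)$, both for the supremum norm and for the norm $\sup_a\|\cdot\|_{L^2(a,a+\eta)}$. Hence $\psi$ is bounded and is the image of $u\in\mathcal H$ under a bounded linear map. The same holds for its limit $u-\sum_{k\in\Z}(-1)^kf(\cdot-k\eta)$ at $+\infty$. This gives $S$.

Consider now the horizontal half-lines going left from the points of $\Gamma$ with $\im\xi\le\pi/2$. On each of them $|z|$ is constant, and $W_r=O(e^{\alpha_r\re\xi})$ uniformly by \eqref{phi}. Iterating \eqref{e} to the left, we see that $z^{1/2}\psi$ stays bounded and converges to a periodic function. This function differs from the values of $z^{1/2}\psi$ in the strip by $O(e^{c\im\xi})$, $c>0$. It is therefore bounded, holomorphic in $z$, and equal to $1$ at $z=0$. The other end is treated in the same way, with $W_r=O(e^{-\beta_r\re\xi})$.
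\end{proof}

\subsection{The first factorisation}
Let $T$ be the matrix defined by $Se_m=\sum_{m'}T_{mm'}e_{m'}$. For $I\subset\Z$, let $T_I$ be its submatrix with rows and columns in $I$.

\begin{proposition}\label{minors}
One has $\|T-1\|<1$ in $\ell^2(\Z)$, and
\[
\lim_{K\to\infty}\frac{\det T_{[m-K,m]}}{\prod_{k=0}^KR_{m-k,0}}=\cM(t_3^{-m}\kappa).
\]
\end{proposition}
\begin{proof}
For $n\le0$ put $\tilde\Psi_{m,n}:=\Psi_{m-n,n}/(p^{n^2/2}R_{m-n,n})$. By Proposition~\ref{lim} and \eqref{shift},
\begin{equation}\label{ends}
L_-\Psi_{m,N}=e_m+O(p^N),\qquad L_+\tilde\Psi_{m,-N}=e_m+O(p^N)
\end{equation}
as $N\to\infty$, uniformly in $m$. For $n<0$, relation \eqref{three} reads
\[
\tilde\Psi_{m,n+1}=\tilde\Psi_{m,n}+p^{-n-1/2}\frac{R_{m-n-1,n}}{R_{m-n-1,n+1}}\tilde\Psi_{m-1,n}.
\]
Hence $\Psi_{m,N}=\sum_{m'}T^N_{mm'}\tilde\Psi_{m',-N}$ with
\[
T^N=A_{N-1}\cdots A_0\,\operatorname{diag}(R_{m,0})\,B_0\cdots B_{N-1}.
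\]
Here $A_n$ and $B_n$ are upper and lower bidiagonal matrices of the form $1+O(p^{n+1/2})$. So $T^N$ converges in the norm $\sum_k\sup_m|T_{m,m+k}|$. Applying $L_+=SL_-$ to $\Psi_{m,N}$ and using \eqref{ends}, we see that the limit is $T$. As $p$ and $\kappa$ are small, $\|T-1\|<1$.

By \eqref{three}, $T^N_{mm'}$ is $p^{N^2/2}R_{m'+N,-N}$ times a sum over paths from $(m,N)$ to $(m'+N,-N)$. The step at time $n$ goes from $(m,n+1)$ either to $(m,n)$, with weight $1$, or to $(m+1,n)$, with weight $w_{m,n}$. We call the latter a \emph{move}.

For $m'=m$, a path makes $N$ moves. They occur at the times $\lambda_j-1-j$, where $N\ge\lambda_0\ge\dots\ge\lambda_{N-1}\ge0$. The path with all $\lambda_j=0$ contributes $R_{m,0}$ to $T^N_{mm}$. By \eqref{flip}, raising $\lambda_j$ from $i$ to $i+1$ multiplies the weight by
\[
X(\kappa_{m+j,i-j})=X(t_1^it_2^jt_3^{-m}\kappa).
\]

By the Lindstr\"om--Gessel--Viennot lemma, $\det T^N_{[m-K,m]}$ is a sum over families of disjoint paths. The $k$-th path starts at $m-k$ and is described by a partition $\lambda^{(k)}$. Disjointness means that $\lambda^{(0)}\supset\lambda^{(1)}\supset\cdots$. The quotient in the proposition, with $T^N$ in place of $T$, is therefore the part of $\cM(t_3^{-m}\kappa)$ coming from plane partitions in an $N\times N\times(K+1)$ box. The series converges absolutely, so we may let $N\to\infty$ and then $K\to\infty$.
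\end{proof}

\subsection{The second factorisation and the proof of Theorem~\ref{T1}}
Apart from $\kappa$, the coefficients of \eqref{E} are real. So $\Psi^*(\xi):=\overline{\Psi(\xi;\bar\kappa)}$ is another solution on $\R$. There $\overline{z^{1/2}}=z^{-1/2}$, and Proposition~\ref{lim} gives
\[
L_-\Psi^*=e_1+\sum_{m<1}u_me_m,\qquad L_+\Psi^*=R^*e_1+\sum_{m>1}u'_me_m.
\]
Since $\bar\hbar=-\hbar$, we have
\[
R^*=\overline{R(\bar\kappa)}=\frac{\Xi(t_3^{-1}\kappa,-\hbar)}{\Xi(\kappa,-\hbar)}.
\]
Thus the row $u=(\dots,u_{-1},u_0,1)$ satisfies $uT_{]-\infty,1]}=(\dots,0,0,R^*)$, whence $R^*\,(T_{]-\infty,1]}^{-1})_{11}=1$. By the Neumann series, this matrix entry is the limit of those of the finite sections. Cramer's rule and Proposition~\ref{minors} now give
\[
R^*=\lim_{K\to\infty}\frac{\det T_{[-K,1]}}{\det T_{[-K,0]}}=\frac{\Xi(\kappa,\hbar)}{\Xi(t_3^{-1}\kappa,\hbar)}\,\frac{\cM(t_3^{-1}\kappa)}{\cM(\kappa)}.
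\]
In other words, $\Xi(\kappa,\hbar)\Xi(\kappa,-\hbar)/\cM(\kappa)$ is invariant under $t_3$.

If $1,\gamma_1,\dots,\gamma_g$ are linearly independent over $\mathbb Q$, an invariant power series is constant, and \eqref{main} follows. The Taylor coefficients in $\kappa$ of both sides of \eqref{main} are continuous in the exponents and holomorphic in the half-plane $\im\hbar>0$. This proves the first statement in general.

In the orbifold case, the product of $X/p$ over an orbit of any $t_a$ equals $1$. So the product of $X/p$ along a segment of boxes parallel to an axis is bounded, locally uniformly where no $\Xi_j$ vanishes. Group the boxes of a plane partition of size $n$ into segments parallel to the axis of their largest coordinate, breaking ties in a fixed way. The other two coordinates $i,j$ satisfy $(i+1)(j+1)\le n^{2/3}$, so there are $o(n)$ segments. The weight of the partition is thus at most $|p|^ne^{o(n)}$. As there are $e^{o(n)}$ plane partitions of size $n$, the series converges, and \eqref{main} extends by analytic continuation. \qed

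\section{The semiclassical expansion}
From now on we are in the orbifold case. We first prove Theorem~\ref{T2}(i). The integral defining $\Phi$ gives, for real $x$,
\[
\log F_r(x)=2\pi\bb\alpha_rx-(1-\gamma_r)\log(1+e^{2\pi\bb x})+\int_\R\frac{e^{-2ixw}\,Q(\bb w)}{2w\sinh(w/\bb)}\,dw,
\]
where $Q(y)=\sinh((1-\gamma_r)y)/\sinh y-(1-\gamma_r)=O(y^2)$. Let $\hbar$ be small and $|\arg\hbar|\le3\pi/4$. Then the last integral is $O(\bb^4)$ uniformly in $x$, so that
\[
|F_r(x)|\le Ce^{-c|\bb x|},\qquad|k_\gamma(x)|\le C|\bb|^{-1}e^{-c|x/\bb|}.
\]
Hence the trace \eqref{tr} is bounded by $C^l/|\hbar|$, and
\begin{equation}\label{apriori}
|\hbar\log\Xi(\kappa,\hbar)|\le C|\kappa|
\end{equation}
in a fixed polydisc. By dominated convergence, as $\bb\downarrow0$ the trace \eqref{tr} multiplied by $2\pi\hbar$ tends to
\[
\int_\R\frac{e^{a_1\xi}\,d\xi}{(1+e^\xi)^{a_1+a_2}}\int_\R\frac{e^{a_3y}\,dy}{(1+e^y)^l}=\frac{\Gamma(a_1)\Gamma(a_2)\Gamma(a_3)}{\Gamma(l)},
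\]
where $(a_1,a_2,a_3)=\sum_n(\alpha_{r_n},\beta_{r_n},\gamma_{r_n})$. Thus $\hbar\log\Xi\to J_0$.

For small $\kappa$, \eqref{apriori} gives $|X_j|\le e^{-c|s|}$ in the sector $|\arg s|\le\pi/4$. The bounded functions $\hbar\log\Xi(\kappa,\hbar)$ and $-\hbar\log\Xi(\kappa,-\hbar)$ are defined on two sectors covering a punctured disc. By Theorem~\ref{T1}, their difference is exponentially small on the overlaps. By the Ramis--Sibuya theorem \cite{LR}, they have a common Gevrey-1 expansion, uniformly in $\kappa$. This expansion is necessarily even, and
\begin{equation}\label{gev}
|J_k(\kappa)|\le C^{k+1}(2k)!.
\end{equation}
The sectors have opening greater than $\pi$, so Watson's theorem completes the proof of (i).

We record three consequences. Put $E_\nu(s):=e^{sZ(\nu)}Y_\nu$ and $E'_\nu(s):=E_{-\nu}(-s)$. These functions have the same expansion, so that $f_\nu(-\zeta)=f_{-\nu}(\zeta)$. First, by Watson's theorem, $f_\nu$ continues with exponential growth along $\ell_0=e^{-\pi i/3}\R_{>0}$, and
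\begin{equation}\label{lap}
E_\nu(s)=s\int_{\ell_0}e^{-sw}f_\nu(w)\,dw,\qquad s\gg0.
\end{equation}
Second, let $\Delta_0=\{|\arg\zeta|\le\pi/3\}$, whose interior contains all $Z_j$ for small $\kappa$. Theorem~\ref{T1} and \eqref{DT} give
\begin{equation}\label{sto}
E'_\nu(s)=\sum_\omega c^{\Delta_0}_{\nu,\omega}\,e^{-sZ(\omega)}E_{\nu+\omega}(s),\qquad s\gg0.
\end{equation}
The right-hand side is $E_\nu$ times a convergent power series in $p$ and the $X_j$.

Third, let $\oint$ denote integration over the circle $|s|=s_0$, with $E_\nu$ used on the upper half and $E'_\nu$ on the lower half. Then
\begin{equation}\label{CH}
2\pi if_\nu(\zeta)=\oint e^{s\zeta}E_\nu\frac{ds}s+\Big(\int_{s_0}^\infty+\int_{-\infty}^{-s_0}\Big)e^{s\zeta}(E'_\nu-E_\nu)\frac{ds}s .
\end{equation}
Indeed, the right-hand side does not depend on the large number $s_0$, and letting $s_0\to\infty$ in its $k$-th derivative at $\zeta=0$ gives $2\pi i\,y_{\nu,k}$.

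\section{Singularities in the Borel plane}
\subsection{An inductive step}
Assume that $\sP(D)$ holds. Choose finitely many closed convex sectors $\Delta$ with disjoint interiors which cover the points $Z(\omega)$ with $\omega$ active. For each of them choose a real linear form $h$, positive on $\Delta\setminus\{0\}$. Suppose that $L,a>0$ satisfy the following conditions for each $\Delta$:
\begin{itemize}
\item $\Delta\cap\{h\le L\}\subset D$;
\item $h(Z(\omega))\ge a$ if $\omega$ is active and $Z(\omega)\in\Delta$;
\item no such point with $h(Z(\omega))\le L+a$ lies on $\partial\Delta$.
\end{itemize}
Let $\ell_0$ be the clockwise boundary ray of $\Delta$, and put
\[
N^\Delta_\nu(\zeta):=\sum_{\omega\ne0,\ h(Z(\omega))\le L+a}\frac{c^\Delta_{\nu,\omega}}{2\pi i}\int_{\ell_0\cap\{h\le L\}}\frac{f_{\nu+\omega}(w)\,dw}{w+Z(\omega)-\zeta}.
\]

\begin{proposition}\label{step}
Let $D'$ be a convex open neighbourhood of $0$ contained in all the half-planes $\{h<L+a\}$. Then $\sP(D')$ holds if and only if the germs at $0$ of all the functions $f_\nu-\sum_\Delta N_\nu^\Delta$ extend holomorphically to $D'$.
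\end{proposition}
\begin{proof}
Let $j^\ell_\nu$ be the sum of the terms with $\omega\ne0$ in \eqref{jump}. For $\ell\subset\Delta$, it is already defined and square integrable on $\ell\cap\{h\le L+a\}$, and it vanishes there for all but finitely many $\ell$. Put
\[
C_\nu^\Delta(\zeta):=\frac1{2\pi i}\sum_{\ell\subset\Delta}\int_{\ell\cap\{h\le L+a\}}\frac{j^\ell_\nu(w)\,dw}{w-\zeta}.
\]
By the theorems of Plemelj and Morera, $\sP(D')$ holds if and only if all $f_\nu-\sum_\Delta C^\Delta_\nu$ extend to $D'$. It remains to show that the germ of $C^\Delta_\nu-N^\Delta_\nu$ extends to $\{h<L+a\}$.

For compactly supported measures in $\Delta$, write $m\equiv_Lm'$ if $m-m'$ acts on functions holomorphic near $\Delta$ as some compactly supported measure in $\Delta\cap\{h\ge L\}$. Let $\St_\ell$ act on families of measures, the term $m_{\nu+\omega}$ being translated by $Z(\omega)$. Terms translated into $\{h>L+a\}$ are dropped, so all sums are finite. Then $\St_\ell$ preserves $\equiv_L$, and $\St_\ell-1$ turns $\equiv_L$ into $\equiv_{L+a}$.

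Let $m^{\ell\pm}_\nu$ be the measure $f^\pm_\nu\,dw$ on $\ell\cap\{h\le L\}$. By \eqref{jump}, $m^{\ell+}\equiv_L\St_\ell m^{\ell-}$. Cauchy's theorem in the triangles between consecutive cuts then gives $m^{\ell-}\equiv_L\St_{<\ell}\,m^{\ell_0}$, where $\St_{<\ell}$ is the product over the rays of $\Delta$ preceding $\ell$. The following sum therefore telescopes:
\[
\sum_{\ell\subset\Delta}(\St_\ell-1)m^{\ell-}\equiv_{L+a}\sum_{\ell\subset\Delta}(\St_\ell-1)\St_{<\ell}\,m^{\ell_0}\equiv_{L+a}(\St_\Delta-1)m^{\ell_0}.
\]
Integrating $1/(w-\zeta)$ against both sides, with $\zeta\notin\Delta$, gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}(ii)}
Let $a=\min_j(1,\re Z_j)$ and $D_L=\{|\re\zeta|<L\}$. By \eqref{sto} and \eqref{CH}, $f_\nu$ is holomorphic in $D_a$. This domain contains no cuts, so $\sP(D_a)$ holds.

Assume $\sP(D_{L'})$ and let $0<L<L'$. We use the sectors $\pm\Delta_0$ with $h=\pm\re$. Formulae \eqref{lap} and \eqref{sto} give, as $s\to+\infty$,
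\[
\frac{E'_\nu-E_\nu}s=\sum_{\substack{\omega\ne0\\ \re Z(\omega)\le L+a}}c^{\Delta_0}_{\nu,\omega}\int_{\ell_0\cap\{\re w\le L\}}e^{-s(w+Z(\omega))}f_{\nu+\omega}(w)\,dw+O(e^{-(L+a)s}).
\]
Hence the integral over $[s_0,\infty[$ in \eqref{CH} differs from $2\pi iN_\nu^{\Delta_0}$ by a function holomorphic in $\{\re\zeta<L+a\}$. The symmetry $(\nu,s,\zeta)\mapsto(-\nu,-s,-\zeta)$ gives the corresponding statement for $-\Delta_0$. The circle integral is entire. By Proposition~\ref{step}, $\sP(D_{L+a})$ holds, and $\sP(\C)$ follows by induction. \qed

\subsection{Proof that (ii) implies (iii)}
Let $\delta$ be the minimum of $|Z(\omega)|$ over active $\omega$. Define
\[
S_\delta=\emptyset,\qquad S_{L+\delta}=\bigcup_{\omega\text{ active},\ |Z(\omega)|<L+\delta}\big(Z(\omega)+(\{0\}\cup S_L)\big).
\]
We claim that the germ of $f_\nu$ at a point $\zeta_0$ of the cut plane, possibly on one side of a cut, continues along every path from $\zeta_0$ which avoids $S_L$ and has length less than $L-|\zeta_0|$. This is clear for $L=\delta$. Assume it for $L$.

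At a point $\zeta\notin S_{L+\delta}$ of a cut with $|\zeta|<L+\delta$, the jump $j_\nu^\ell$ is then analytic. So $f_\nu$ continues across the cut and changes by $\pm j^\ell_\nu$. Each term of $j^\ell_\nu$ is a multiple of a germ of some $f_{\nu+\omega}$ at the point $\zeta-Z(\omega)$, whose modulus is at most $|\zeta|-\delta$. By the inductive hypothesis, it continues along the rest of the path. After a small deformation the path crosses the cuts finitely many times, which proves the claim for $L+\delta$. \qed

\section{Continuation in the moduli}
\subsection{Gevrey estimates}
Let $\vartheta_r=\kappa_r\partial_{\kappa_r}$. The first statement below is the familiar description of quantum corrections to periods by differential operators, cf.\ \cite{Ha}.

\begin{proposition}\label{Gev}
There are polynomials $P_{k,r}$ of degree at most $4k$ such that $\partial_{\kappa_r}J_k=P_{k,r}(\vartheta)\partial_{\kappa_r}J_0$. The functions $J_k(j\kappa)$ continue to $B$ and satisfy \eqref{gev} locally uniformly there.
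\end{proposition}
\begin{proof}
Let $H=\sum_aU_a=1+e^\xi+e^y+\sum_r\kappa_re^{m_r}$, with $m_r=\alpha_r\xi+\gamma_ry$, be the Weyl symbol of $\Oop_\kappa$. Its formal inverse $I=\sum_k\hbar^kI_k$ solves $\sum_aU_ae^{i\hbar\partial_a}I=1$, where $\partial_a$ is a constant vector field annihilating $U_a$. By induction, $I_k$ is a linear combination, with coefficients independent of $\kappa$, of the functions $U^n/H^{|n|+1}$ with multi-indices $|n|\le2k$.

Let $\bb>0$ be small. Let $\boldsymbol I$ be the quantisation of the first $N$ terms of $I$ at $\kappa=0$. Its symbol is $O(1/H)$ in a complex tube around $\R^2$. The Calder\'on--Vaillancourt theorem thus gives $\Oop_0\boldsymbol I=1+O(\hbar^N)$ in norm. The bounded operators $\tilde\rho_r=\Phi(\xop-\frac{i\bb}2)\rho_r\Phi(\xop-\frac{i\bb}2)^{-1}$ have the same cyclic integrals \eqref{tr} as the $\rho_r$. By \eqref{fact}, $\tilde\rho_r\Oop_0\boldsymbol I=e^{m_r}\boldsymbol I$, so that $\tilde\rho_r=e^{m_r}\boldsymbol I(1+O(\hbar^N))$. The symbol of $e^{m_r}\boldsymbol I$ decays exponentially. The Weyl calculus therefore computes the expansions of all traces, and
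\[
\partial_{\kappa_r}J_k=\frac1{2\pi}\iint_{\R^2}e^{m_r}I_{2k}\,d\xi\,dy .
\]

Each integral $\iint e^{m_r}U^n/H^{|n|+1}$ is a multiple of the $n$-th derivative at $c=(1,\dots,1)$ of $\iint e^{m_r}/\sum_ac_aU_a$. After translating $\xi$ and $y$, the latter is a monomial in $c$ times $2\pi\partial_{\kappa_r}J_0$, with each $\kappa_{r'}$ multiplied by a monomial in $c$. This proves the first statement.

By Stirling's formula, the coefficient of $\kappa^l$ in $\partial_{\kappa_r}J_0$ has modulus at least $c^{|l|+1}$. So \eqref{gev} and Cauchy's inequalities give $|P_{k,r}(l)|\le C^{k+|l|+1}(2k)!$ for $l\in\Z^g_{\ge0}$. Newton's interpolation formula now gives
\[
P_{k,r}(\vartheta)=\sum_{|n|\le4k}b_n\,\frac{\kappa^n\partial_\kappa^n}{n!},\qquad|b_n|\le C_1^{k+1}(2k)!,
\]
the $b_n$ being finite differences of $P_{k,r}$ at $0$. It remains to apply this operator to the continuation of $\partial_{\kappa_r}J_0(j\kappa)$, use Cauchy's inequalities, and integrate.
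\end{proof}

Convolution preserves holomorphy in a disc. Hence all $f_\nu$ are holomorphic in $(\sigma,\zeta)$ for $\sigma\in B$ and $\zeta$ in a disc whose radius is locally uniform in $\sigma$ and independent of $\nu$.

\subsection{Proof of Theorem~\ref{T3}}
Let $\varrho(\sigma)\in\,]0,\infty]$ be the supremum of the radii of the discs $D$ centred at $0$ such that $\sP(D)$ holds on a neighbourhood of $\sigma$. The function $u=-\log\varrho$ is upper semicontinuous. We show that it is subharmonic in local coordinates.

Let $\varrho(\sigma_1)<\infty$. By (a), there is $\delta>0$ with $|Z(\omega)|\ge\delta$ for all active $\omega$ near $\sigma_1$. Divide the plane into sectors $\Delta$ of half-angle at most $\varepsilon$ whose boundary rays miss $Z(\Lambda)$ at $\sigma_1$. Let $h$ be the orthogonal projection onto the bisector of $\Delta$, and $a=\delta\cos\varepsilon$. For small $\varepsilon$ we can choose $L>0$ with
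\[
L/\cos\varepsilon<\varrho(\sigma_1)<L+a .
\]
Then Proposition~\ref{step} applies at all $\sigma$ near $\sigma_1$.

By (a), we may extend the sum defining $N^\Delta_\nu$ to a finite set of $\omega$ independent of $\sigma$, since the added terms are holomorphic in $\{h<L+a\}$. By (b), its coefficients are constant. By Hartogs' lemma, $f_\nu(w)$ is jointly holomorphic in $\sigma$ and in $w$ near $\ell_0\cap\{h\le L\}$. So the functions $f_\nu-\sum_\Delta N^\Delta_\nu$ are holomorphic in $(\sigma,\zeta)$ on a common neighbourhood of $(\sigma_1,0)$.

Let $H_{\nu,k}(\sigma)$ be their Taylor coefficients in $\zeta$. The upper regularisation $v$ of $\sup_\nu\limsup_k\frac1k\log|H_{\nu,k}|$ is plurisubharmonic or identically $-\infty$. Put $c=-\log(L+a)<u(\sigma_1)$. Proposition~\ref{step} says that $\max(u,c)=\max(v,c)$. Thus $\max(u,c)$ is subharmonic near $\sigma_1$.

Suppose that $\chi$ is harmonic and $u-\chi$ has a local maximum, equal to $0$, at $\sigma_1$. Then $\chi>c$ nearby, so $\max(u,c)-\chi$ has the same local maximum and vanishes near $\sigma_1$. Hence $u=\chi$ near $\sigma_1$. This maximum principle shows that $u$ is subharmonic or identically $-\infty$.

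By Theorem~\ref{T2}, $u=-\infty$ on a neighbourhood of the base point. Therefore $u=-\infty$ on all of $B$. This is (ii), and (iii) follows as before. \qed

\end{document}
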